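\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newenvironment{citethm}[1]{\par\medskip\noindent{\bf Theorem \ref{#1}.} \it}{\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Nef}{\overline{K(X)}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\title{Calabi-Yau manifolds with positive second Chern class and their K\"ahler cone}
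\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wilson's conjecture that the K\"ahler cone of a Calabi-Yau threefold with positive second Chern class is rational polyhedral, together with its analogue in every dimension. For an arbitrary Calabi-Yau $n$-fold we prove a local form of Morrison's cone conjecture on the set where $c_2.D^{n-2}>0$.
\end{abstract}

\section{Introduction}

By a Calabi-Yau manifold we mean a simply connected complex projective manifold $X$ of dimension $n\ge3$ with $K_X=\cO_X$ and $H^0(\Omega^p_X)=0$ for $0<p<n$. We fix an ample divisor $A$. We call $c_2(X)$ \emph{positive} on a set of nef classes if there is a $c>0$ with
$$c_2(X).\alpha^{n-2}\ \ge\ c\,A^2.\alpha^{n-2}$$
for all $\alpha$ in the set. This holds on the whole nef cone $\Nef$ if $c_2(X)$ is big as a cycle class. It also holds if $c_2(X).D^{n-2}>0$ for all nef $D\ne0$, and for $n=3$ it is equivalent to this last condition.

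Wilson \cite{Wi94} conjectured that $\Nef$ is rational polyhedral for a threefold with positive $c_2$. This is a special case of Morrison's cone conjecture \cite{Mo}. The nef cone is locally rational polyhedral at big classes \cite{Ka88,Wi92}, so the problem lies in the nef classes of volume zero. K\"uhnel \cite{Ku} confirmed the conjecture for hypersurfaces in $\mathbb P^2$-bundles over $\mathbb P^2$ with $\rho(X)=2$ and $c_3(X)\le-54$. Oguiso and Peternell \cite{OP} showed that a threefold with positive $c_2$ has finitely many fibrations, and the case $\rho(X)=2$ was studied further in \cite{Og,LP}. According to the recent preprint \cite{OA2}, every \emph{rational} nef class is semiample. That does not exclude irrational extremal rays, nor the accumulation of rational ones.

Our main result has no restriction on the dimension or the Picard number.

\begin{citethm}{main}
Let $X$ be a Calabi-Yau manifold with $c_2(X)$ positive on $\Nef$. Then $\Nef$ is spanned by finitely many semiample divisors.
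\end{citethm}

Wilson's conjecture follows, also for threefolds that are not simply connected (Corollary \ref{three}). The theorem is deduced from a local statement about the Dirichlet domain
$$\cD=\{\alpha\in\Nef\mid g\alpha.A^{n-1}\ge\alpha.A^{n-1}\text{ for all }g\in\Aut(X)\}.$$
The translates of $\cD$ cover the ample cone. By \cite{Lo}, Morrison's conjecture holds for $X$ as soon as $\cD$ is spanned by finitely many semiample divisors.

\begin{citethm}{local}
Let $X$ be any Calabi-Yau manifold and $0\ne D\in\cD$. Assume that $c_2(X)$ is positive on a neighbourhood of $D$ in $\Nef$, for instance that $c_2(X).D^{n-2}>0$. Then $\cD$ coincides near $D$ with a cone spanned by finitely many semiample divisors.
\end{citethm}

We do not prove Morrison's conjecture in full, but we locate what remains.

\begin{citethm}{rest}
Morrison's conjecture holds for a Calabi-Yau manifold $X$, unless the following occurs. The general fibre $F$ of some contraction of $X$ (possibly $F=X$) has dimension $d\ge3$ and carries a nef class $D$ of numerical dimension $0<\nu<d$ with
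$$c_2(F).D^{\mu}.A^{d-2-\mu}=0,\qquad \mu=\min(\nu,d-2).$$
\end{citethm}

The proof has two parts. In Section 3 we show that positivity of $c_2$ forces the Seshadri constant of $D+sA$ to be small as $s\to0$. The hardest case is $\nu=d-1$, where infinitely many rigid divisors may approach $D$. A small Seshadri constant yields a fibration with rationally connected base. In Section 4 we use the cone conjecture on that base, proved by F.~Xu \cite{Xu}, to move $D+sA$ into a fixed rational polyhedral cone.

Several techniques are borrowed. Fibrations are obtained from small Seshadri constants as in \cite{EKL,HK,Na}. The use of weak positivity in Lemma \ref{lambda} follows Viehweg \cite{Vi}, and the use of translations follows Kawamata \cite{Ka97}. Estimates by symmetric differentials on Calabi-Yau threefolds, in a region where all prime divisors have large degree, occur in K.~Xu's work \cite{XuK}.

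We rely on several recent preprints, stated in Section 2. Among them is the existence of good minimal models in dimension at most $n$, which is classical for $n=3$ and is taken from \cite{OA1} for $n\ge4$.

\section{Notation}

A \emph{$K$-trivial variety} is a projective $\Q$-factorial terminal variety with $K\sim0$. Birational $K$-trivial varieties are isomorphic in codimension one, and we identify their divisor classes.

\begin{center}
\begin{tabular}{|l|l|}
\hline
$N^1(X)$ & the real numerical divisor classes\\
$K(X)$, $B(X)$ & the ample cone and the effective cone\\
$x\le y$ & $y-x$ is pseudo-effective\\
$P_\sigma$, $N_\sigma$ & the two parts of the divisorial Zariski decomposition\\
$\eps(\alpha)$ & the Seshadri constant at a very general point\\
$a\lesssim b$ & $a\le Cb$ with $C$ independent of the running parameters\\
$a\ll b$ & $a/b\to0$\\
\hline
\end{tabular}
\end{center}

A \emph{fibration} is a dominant rational map $f:X\dashrightarrow Y$ with irreducible general fibre of positive dimension; $Y$ may be a point. We define $f^*$ by pulling back to a resolution and pushing forward to $X$. A prime divisor is \emph{$f$-exceptional} if its image has codimension at least two.

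We quote the following results. In (Q2) and (Q3), $X$ is a Calabi-Yau manifold.

\begin{itemize}
\item[(Q1)] \emph{Projective klt pairs with pseudo-effective log canonical class have good minimal models} \cite[Thm.~11.1]{OA1}. We use three standard consequences for klt Calabi-Yau pairs. Nef effective classes are semiample. An effective class that is not big has degree zero on a covering family of curves. A rational polyhedral subcone of the effective cone meets the ample cones of only finitely many small $\Q$-factorial modifications, and it meets their nef cones in rational polyhedral cones (see \cite{GLSW}).

\item[(Q2)] \emph{If $N$ runs through big integral classes of bounded volume on $X$, the classes $P_\sigma(N)$ lie in finitely many $\Bir(X)$-orbits.} Indeed, by \cite[Cor.~1.6]{Bi} the polarised ample models are bounded. So a fixed multiple of $P_\sigma(N)$ is nef and Cartier on a $K$-trivial model in a bounded family. By \cite[\S4]{Se} these models are finite up to isomorphism, and each has finitely many orbits of nef and big Cartier classes of given volume.

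\item[(Q3)] \emph{Up to $\Bir(X)$, the $K$-trivial models of $X$ have finitely many fibrations in elliptic curves, abelian surfaces or K3 surfaces.} These fibrations are birationally bounded by the first main theorem of \cite{EFGMS}, whose proof (\S\S4, 7) bounds the fibrations together with their total spaces. Take relative minimal models of the bounding families and use noetherian induction. This gives, for each $f$, a very ample $H$ on a model of the base and a movable big integral class $M\ge f^*H$ of bounded volume. Since $f$ is the Iitaka fibration of $f^*H$, the claim follows from (Q2).

\item[(Q4)] \emph{For a rationally connected $\Q$-factorial klt Calabi-Yau pair $(Y,\Delta)$, the translates of one rational polyhedral subcone under pseudo-automorphisms cover $B(Y)$} (\cite[Thm.~1.3]{Xu} with (Q1) and \cite{GLSW}). \emph{The cone conjecture holds for $K$-trivial surfaces over any field of characteristic zero} \cite[Thm.~3.8]{MS}.

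\item[(Q5)] \emph{If $\pi:W\to Y$ is a surjective morphism of projective manifolds with connected fibres and $(W,\Delta)$ is a log smooth klt pair, then $\pi_*\cO(m(K_{W/Y}+\Delta))$ is weakly positive for divisible $m$} \cite[Thm.~4.13]{Ca}. In particular its determinant is pseudo-effective.
\end{itemize}

\section{Seshadri constants of $K$-trivial varieties}

\subsection{The fibration given by a small Seshadri constant}

\begin{lemma}\label{wronski}
Let $X$ be $K$-trivial and let $f:X\dashrightarrow Y$ be a fibration without exceptional divisors, with $Y$ $\Q$-factorial. Put $\Lambda=-f^*K_Y$, and let $\pi:W\to Y$ resolve $f$. Let $M$ be a Cartier divisor on $X$ such that $\mathcal V=\pi_*\cO_W(M)$ has rank $r>0$. If the non-zero sections of $M$ on a general fibre have order at most $w$ at a general point, then
$$f^*c_1(\mathcal V)\le r(M+w\Lambda).$$
\end{lemma}

\begin{proof}
Let $\cF\subset T_X$ be the foliation defined by $f$. Since $K_X=0$, the class $\Lambda-K_\cF$ is that of the ramification divisor, which is effective and vertical. Torsion-free quotients of $\Omega_X$ have pseudo-effective determinant \cite{CP}. Hence $K_\cF\ge0$, and $\mu_{\max}(\cF^\vee)\le K_\cF.\gamma$ for every movable curve class $\gamma$. By \cite{GKP,BDPP}, every subsheaf $\mathcal G\subset\Sym^i\cF^\vee$ satisfies $c_1(\mathcal G)\le i\rk(\mathcal G)\Lambda$.

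Outside codimension two, filter $f^*\mathcal V$ by the order of vanishing along the leaves. The $i$-th graded piece embeds into $\Sym^i\cF^\vee\otimes\cO(M)$ and is zero for $i>w$. Adding first Chern classes gives the claim.
\end{proof}

In what follows, the general fibre $Z$ of $f$ is taken in the normalised graph $U$ of $f$. As $X$ is terminal and $\Q$-factorial, $K_U$ is an effective divisor whose support is the exceptional locus of $U\to X$. So $K_Z=K_U|_Z$ is effective, and it is zero exactly when $f$ is almost holomorphic. We often drop the index of a sequence.

\begin{lemma}\label{gap}
Let $\alpha_i$ be nef and big rational classes on $K$-trivial $n$-folds $X_i$, and let $\eps_i=\eps(\alpha_i)$. After passing to a subsequence there are fibrations $f_i:X_i\dashrightarrow Y_i$ without exceptional divisors, with $Y_i$ smooth and fibres $Z_i$ of dimension $j$, nef $\Q$-divisors $L_i$ on $Y_i$, and numbers $t_i\gg\eps_i$ such that
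\begin{enumerate}
\item[(i)] $\alpha^j.Z\lesssim\eps^j$;
\item[(ii)] $\eps(L)\ge t$, $L+tK_Y\ge0$ and $f^*L\le2\alpha$, unless $Y$ is a point;
\item[(iii)] there is an effective $\Q$-divisor $\Theta\equiv3\alpha|_Z$ such that $\Theta-tK_Z$ is effective.
\end{enumerate}
\end{lemma}

\begin{proof}
For very general $x$, let $B_u(x)$ be the base locus of the effective $\Q$-divisors $\sim_\Q\alpha$ with multiplicity $>u$ at $x$. The successive minima $e_1\ge\dots\ge e_n$ are defined by
$$e_l=\inf\{u\mid\operatorname{codim}_xB_u(x)<l\}.$$
By \cite{AI} we have $e_n=\eps$ and $\alpha^n\le n!\,e_1\cdots e_n$. If $e_1\lesssim\eps$ along a subsequence, we take a point for $Y$. Otherwise we may assume $e_{n-j+1}\lesssim\eps\ll e:=e_{n-j}$ for some $1\le j<n$.

Put $\tau=2e_{n-j+1}$. For $\tau\le u<e$, the set $B_u(x)$ has dimension $j$ at $x$. Let $Z_x\ni x$ be a $j$-dimensional component of $B_\tau(x)$. By the differentiation lemma \cite{EKL,Na,AI}, a divisor $\sim_\Q\alpha$ with multiplicity $u$ at $x$ has multiplicity at least $u-\tau$ along $Z_x$. So for very general $y\in Z_x$, every choice of $Z_y$ lies in $B_{3\tau}(x)$, and hence equals $Z_x$. Thus the $Z_x$ are the fibres of a fibration $f$.

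For $l=1,\dots,n-j$ choose successively divisors $\sim_\Q\alpha$ with multiplicity $>e_l/2$ at $x$ that meet properly near $x$. They have multiplicity at least $e_l/4$ along $Z_x$. Since $\alpha$ is nef, we get $(\alpha^j.Z)\prod_{l\le n-j}(e_l/4)\le\alpha^n$. This proves (i).

Choose $Y$ smooth such that $f$ has an equidimensional normal model $\pi:W\to Y$, and put
$$L=\frac{\pi_*(\alpha^{j+1})}{(j+1)\,\alpha^j.Z}.$$
This class is nef. Let $C$ be a curve through $y=f(x)$, and let $Z'$ be the variety swept out by the fibres over $C$. There is a divisor $\sim_\Q\alpha$ with multiplicity $>e/2$ at $x$ that does not contain $Z'$. Intersecting it with $Z'$ gives $\alpha^{j+1}.Z'\ge\frac e4\mult_y(C)\,\alpha^j.Z$. Hence $\eps(L)\ge e/4n$.

Let $k=\dim Y$. For rational $u<\eps(L)$ and large divisible $m$, the bundle of $um$-jets of $mL$ is generically generated. Its determinant is a positive multiple of $L+\frac u{k+1}K_Y$. So $L+tK_Y\ge0$ for a rational $t$ close to $e/8n^2$, and therefore $t\Lambda\le f^*L$.

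A section of $m\alpha$ on $Z$ has order at most $m\,\alpha^j.Z/\eps^{j-1}\lesssim m\eps$ at a very general point. Asymptotic Riemann-Roch over general curves in $Y$ gives $c_1(\pi_*\cO(m\alpha))=rm(L+o(1))$, where $r$ is the rank. Now Lemma \ref{wronski} yields
$$f^*L\le\alpha+C\eps\Lambda\le\alpha+(C\eps/t)f^*L.$$
This proves (ii). In particular $3\alpha-tK_\cF$ is big. Since $K_\cF|_Z-K_Z$ is $\Q$-linearly equivalent to an effective divisor \cite[\S3]{AD}, we obtain (iii).
\end{proof}

\begin{lemma}\label{bounded}
In Lemma \ref{gap}, assume that the $X_i$ are birational to one $K$-trivial manifold $X$ with ample divisor $A$, and that $\alpha_i\ge c\,\eps_iA$ for a fixed $c>0$. Then, after passing to a subsequence, $f_i=f$ is independent of $i$ and almost holomorphic on every $X_i$. On the fibres $Z\subset X_1$ we have $\alpha_i|_Z\lesssim\eps_iA|_Z$.
\end{lemma}

\begin{proof}
On a common resolution, $\alpha$ and $A$ are nef and $\alpha\ge c\eps A$. So (i) gives $A^j.Z\lesssim1$ and $\alpha.A^{j-1}.Z\lesssim\eps$. Hence the images of the fibres in $X$ have resolutions $\hat Z$ in a bounded family. Pull $\Theta$ back to a common resolution of $Z$ and $\hat Z$, and push it forward to a divisor $\hat\Theta$ on $\hat Z$. Its degree, and so each of its multiplicities, is $\lesssim\eps$.

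Suppose $E$ is a component of $K_Z$ with coefficient $a\ge1$. The canonical form of $Z$ is regular on $\hat Z$, so $E$ has log discrepancy at most $a+1$ over $\hat Z$. By (iii) and the negativity lemma,
$$ta\le\ord_E\Theta\le\ord_E\hat\Theta\lesssim\eps(a+1).$$
This is impossible for large $i$. So $f_i$ is almost holomorphic on $X_i$.

A general fibre $Z$ now has trivial normal bundle, and $X_i\dashrightarrow X$ is an isomorphism along $Z$ outside codimension two in $Z$. So the image of $Z$ in $X$ has at most $n-j$ independent normal vector fields. Take the closure of the union of all these families of fibres in the Chow variety of $X$. On each of its finitely many components the Kodaira-Spencer map is generically injective, so each component has dimension at most $n-j$. Thus every family is a component, and there are finitely many $f_i$. The last assertion follows from $\alpha.A^{j-1}.Z\lesssim\eps$.
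\end{proof}

\subsection{Symmetric differentials and the second Chern class}

For the rest of Section 3, $F$ is a $K$-trivial manifold of dimension $d\ge3$, and $A$ is very ample with $\Omega_F\otimes\cO(A)$ ample. We fix a nef class $D$ of numerical dimension $\nu<d$ and put $\alpha_s=D+sA$. Recall that $\Omega=\Omega_F$ is semistable of degree zero for every choice of polarisations. Let $\xi$ be the tautological class on $\mathbb P(\Omega)$.

\begin{lemma}\label{sym}
There is a constant $C_d$ with the following property. If $\beta$ is an ample rational class with $\eps(\beta)>C_d$, then $\Sym^k\Omega\otimes\cO(k\beta)$ is generically generated for all large divisible $k$.
\end{lemma}

\begin{proof}
We assume $\eps(\beta)>1$ and prove the assertion for a bounded multiple of $\beta$. Fix a large integer $M=M(d)$, and let $m$ be large and divisible. Filter $H^0(mM\beta)\otimes H^0(m\beta)$ by the order along the diagonal of $F\times F$.

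Suppose a section has order $>m$ along the diagonal. Then its leading term in the first variable, at a general point $x$, has zero $m$-jet at $x$ in the second variable. As $m\beta$ generates these jets, such sections have codimension at least $h^0(mM\beta)\binom{m+d}d$.

The $j$-th graded piece lies in $H^0(\mathcal G_j)$, where $\mathcal G_j\subset\Sym^j\Omega\otimes\cO(m(M+1)\beta)$ is the subsheaf generated by global sections. By semistability and Langer's bound for sections \cite[Thm.~3.3]{La},
$$h^0(\mathcal G_j)\le(1+o(1))\rk(\mathcal G_j)\,m^d(M+1)^d\beta^d/d!$$
uniformly for $j\le m$. Therefore
$$\sum_{j\le m}\rk\mathcal G_j\ \ge\ \Big(\Big(\frac M{M+1}\Big)^d-o(1)\Big)\sum_{j\le m}\rk\Sym^j\Omega.$$
For $M$ large there is thus a $j\in[m/2,m]$ such that the corank of $\mathcal G_j$ is less than $\frac1d\rk\Sym^l\Omega$, where $l=\lceil j/2\rceil$.

The $l$-th power of the determinant is a non-zero $SL_d$-invariant $d$-linear form $\tau$ on $\Sym^l\Omega_x$. Since $K_F=0$, Cayley's transvectant
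$$(\varphi_1,\dots,\varphi_d)\mapsto\big[\,v\mapsto\tau(\partial_v^{j-l}\varphi_1,\dots,\partial_v^{j-l}\varphi_d)\,\big]$$
is a map of bundles $(\Sym^j\Omega)^{\otimes d}\to\Sym^{d(j-l)}\Omega$. For general $x$ and $0\ne v\in T_x$, the subspace $G=\partial_v^{j-l}\mathcal G_{j,x}$ has codimension less than $\frac1d\dim\Sym^l\Omega_x$.

We claim that $\tau$ does not vanish on $G^{\otimes d}$. Choose an $SU_d$-invariant metric with $|\tau|=1$. By Schur's lemma, restricting one argument of $\tau$ to $G^\perp$ gives a form of squared norm $\operatorname{codim}G/\dim\Sym^l\Omega_x<1/d$. If $\tau$ vanished on $G^{\otimes d}$, these $d$ squared norms would add up to at least $1$. This proves the claim.

So the stable base locus of $\xi+5(M+1)\beta$ does not dominate $F$. After adding one more $\beta$, the same holds for the augmented base locus. Large divisible multiples then restrict surjectively to a general fibre of $\mathbb P(\Omega)\to F$.
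\end{proof}

Let $S$ be a general complete intersection surface of large multiples of an ample rational class $h$. We divide all intersection numbers, lengths and dimensions on $S$ by the product of these multiples, so that $S$ counts as $h^{d-2}$. Put $\cS=\Sym^k\Omega|_S$ and $r=\rk\cS$. Then
\begin{equation}\label{ch2}
-\ch_2(\cS)=rk^2\Big(\frac{c_2(F).S}{d(d+1)}+o(1)\Big)\qquad(k\to\infty).
\end{equation}

\begin{thm}\label{low}
If $\nu\le d-2$ and $c_2(F).\alpha_s^{d-2}\gtrsim s^{d-2-\nu}$, then $\eps(\alpha_s)\lesssim s$.
\end{thm}

\begin{proof}
Let $\beta$ be as in Lemma \ref{sym}. Then $\cS(k\beta+kA)$ contains $\cO(kA)^{\oplus r}$ and has no higher cohomology for large $k$. By Riemann-Roch and (\ref{ch2}),
$$\frac{c_2(F).h^{d-2}}{d(d+1)}\le(\beta.A+\tfrac12\beta^2).h^{d-2}.$$
By continuity we may take $h=\alpha_s$ and $\beta=2C_d\alpha_s/\eps$, where $\eps=\eps(\alpha_s)$. Dividing by $s^{d-2-\nu}$ gives $1\lesssim s/\eps+(s/\eps)^2$.
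\end{proof}

\subsection{The case $\nu=d-1$}

\begin{thm}\label{high}
If $\nu=d-1$ and $c_2(F).D^{d-2}>0$, then $\eps(\alpha_s)\le s^{2/5}$ for a sequence $s\to0$.
\end{thm}

We prepare the proof by two lemmas. Put $\delta=D^{d-1}$ and $q(x,y)=x.y.D^{d-2}$. By the Hodge index theorem, $q$ is negative semidefinite on $\delta^\perp$, and a class $x\in\delta^\perp$ has $q(x,x)=0$ exactly when $x.D^{d-2}\in\R\delta$.

Call a prime divisor $E$ \emph{null} if $E.\delta=0$. Call it a \emph{root} if it is null, $E.D^{d-2}\not\equiv0$, and $E$ is covered by curves $\ell$ with $D.\ell=0$.

For $\sigma\to0$ choose rational classes $h=\alpha_\sigma+O(\sigma)$ with $h-\alpha_\sigma$ ample, and surfaces $S$ as above. Let $-\mu(E)\le0$ be the minimal slope of $\Omega$ on the normalisation of $E\cap S$.

\begin{lemma}\label{roots}
\begin{enumerate}
\item[(i)] If $E$ is a root, the class of $\ell$ is a positive multiple of $E.D^{d-2}$.
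\item[(ii)] If $E$ is null but not a root, then $q(E,E)=0$, and $\mu(E)\to0$ as $\sigma\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $x.E.D^{d-2}>0$, Siu's bigness criterion shows that $(D+sx)|_E$ is big for small $s$. So $x.\ell>0$, and the two linear forms are proportional.

(ii) We have $\mu(E)\le A.E.S$, which settles the case $E.D^{d-2}\equiv0$. Otherwise let $E'$ be the normalisation of $E$, and let $C\subset E'$ be the preimage of $S$. Suppose $\mu_{\max}(T_{E'}|_C)\ge c>0$ for a sequence $\sigma\to0$. Miyaoka's bend and break \cite{SB}, applied to the maximal destabilising subsheaf, gives covering curves of $h$-degree $\lesssim h^{d-1}.E\lesssim\sigma$. They have bounded $A$-degree, so one family has $D$-degree zero, and $E$ is a root. Hence $\mu_{\max}(T_{E'}|_C)\le o(1)$, and in particular $K_{E'}.C\ge-o(1)$.

By adjunction, $E|_{E'}$ is the sum of $K_{E'}$ and the conductor. Since $E.C\to q(E,E)\le0$, we get $q(E,E)=0$, and the degree of the conductor on $C$ tends to zero. Along a branch of multiplicity $m$, the sheaf $T_{E'}|_C$ has colength $m-1$ in its saturation in $T_F|_C$, and the conductor has order at least $(m-1)^2$. So the saturation also has $\mu_{\max}\le o(1)$. The quotient line bundle embeds into $\cO(E)|_C$. Thus $\mu(E)\to0$.
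\end{proof}

\begin{lemma}\label{affine}
Suppose $q(N,N)=0$ for an effective $\R$-divisor $N\ne0$ supported on roots. Then $F$ is covered by curves of $D$-degree zero.
\end{lemma}

\begin{proof}
Take $N$ with minimal support. Its components $E_a$ are then connected by the relation $q(E_a,E_b)>0$. Let $\ell_a$ be their covering curves. By Lemma \ref{roots} we have $N.\ell_a=0$, and $\delta$ is a positive combination of the $\ell_a$.

Let $H\in|A|$ be very general. Then $D|_H$ is big. Let $u_0$ be maximal such that $(D-u_0N)|_H$ is pseudo-effective, and put $P=D-u_0N$.

\emph{Step 1: $P$ is pseudo-effective, and $uN\le P+sA$ implies $u\lesssim s$.} There is a non-zero movable class $\gamma$ on $H$ with $P.\gamma=0$. Then $D.\gamma>0$, so $N.\gamma>0$. This gives the second assertion.

For the first, put $x_u=D+sA-uN$ and assume that $x_u$ is big. Let $M$ be the nef part of a Fujita approximation of $x_u$ whose fixed part does not contain $E_a$. Then $(M-sA).\ell_a\le0$, so $M-sA$ is not big on $E_a$. Siu's criterion gives
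$$M^{d-1}.E_a\le(d-1)s\,M^{d-2}.H.E_a.$$
Restricted volumes are computed by such approximations \cite{ELMNP}, and they give the derivatives of the volume \cite{BFJ}. Hence
$$-\frac{\partial}{\partial u}\vol(x_u)\le-d\,s\,\frac{\partial}{\partial u}\vol(x_u|_H).$$
Now $\vol(x_0)\ge d\,s\,D^{d-1}.A$ and $\vol(x_0|_H)=D^{d-1}.A+O(s)$. So $\vol(x_u)\ge d\,s(\vol(x_u|_H)-O(s))$ as long as $x_u$ is big. For fixed $u<u_0$ it follows that $x_u$ is big for all small $s$.

\emph{Step 2: a Seshadri bound.} Choose rational classes $\alpha'_s=P+sA_s$ with $A_s-A$ and $2A-A_s$ ample. By \cite{BCHM}, $M_s=P_\sigma(\alpha'_s)$ is rational, and it is nef and big on a $K$-trivial model $F_s$ of $F$. We have $M_s\ge sA$. We claim that $\eps:=\eps(M_s)\lesssim s$.

Suppose $\eps\gg s$ along a sequence. For large divisible $m$, the class $m\alpha'_s$ generates the jets of order $J=\lfloor m\eps/2\rfloor$ at a general point. So some $R=\binom{J+d}d$ sections have a non-zero Wronskian, which is a section of $Rm\alpha'_s$. We estimate its multiplicity at a general point $p\in\ell_a\subset E_a$.

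Put $n_b=\binom{b+d-2}{d-2}$. The leading terms of the sections of order $b$ along $\ell_a$ are sections of the $b$-th symmetric power of the conormal bundle on the normalisation of $\ell_a$, twisted by $m\alpha'_s$. They span a space of dimension $\lesssim n_b(ms+b+1)$. On the other hand, the $i$-jets at $p$ contain $n_b(i+1-b)$ monomials of order $b$ along $\ell_a$. Sum over $b\le\theta i$ for a small fixed $\theta>0$. For $J/2\le i\le J$ we find that the sections span a subspace of codimension $\gtrsim J^d$ in the $i$-jets at $p$.

So, for a suitable basis of our $R$ sections, the sum of the orders at $p$ exceeds the sum of the orders of the derivatives in the Wronskian by $\gtrsim RJ$. The Wronskian therefore vanishes to order $\gtrsim Rm\eps$ along every $E_a$. Thus $\eps N\lesssim\alpha'_s$, which contradicts Step 1.

\emph{Step 3: the fibration.} Apply Lemmas \ref{gap} and \ref{bounded} to a sequence $M_s$. We get a fixed fibration $f$, classes $L$, and numbers $t\gg s$. On the fibres $Z$ in one fixed model we have $M_s|_Z\lesssim sA|_Z$. So $P_\sigma(P)|_Z\equiv0$, and
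$$D|_Z\equiv(u_0N+N')|_Z,\qquad N'=N_\sigma(P),$$
is effective. It suffices to show that $D|_Z$ is not big. For then (Q1) gives covering curves of degree zero, and by the negativity lemma they also have $D$-degree zero on $F$. We may thus assume that $Y$ is not a point.

\emph{Step 4: all $E_a$ are vertical.} Suppose $N'|_Z$ is big. Fix a small $\theta>0$ and a rational divisor $\Delta$ between $\frac\theta2N'$ and $\theta N'$. By (Q5), for every ample $\Q$-divisor $H'$ on $Y$, the multiples of $\Lambda+\Delta+f^*H'$ cut out linear systems on $Z$ whose moving parts have normalised degree at least a fixed $c>0$. With $t'=\min(t/3,1)$, the class
$$\alpha'_s-t'(\Lambda+\Delta)=(M_s-t'\Lambda)+(N_\sigma(\alpha'_s)-t'\Delta)$$
is big. So $M_s|_Z$ has degree at least $ct'\gg s$, a contradiction.

\emph{Step 5: some $E_a$ is horizontal.} The class $f^*L$ is movable, so $f^*L.\ell_b\ge0$ for all $b$. Since $f^*L.\delta\le2\alpha'_s.\delta\lesssim s$, we get $f^*L.\ell_a\lesssim s$.

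Fix a smooth model $Y$ of the base such that the normalised graph $\pi:U\to Y$ of $F\dashrightarrow Y$ is equidimensional. Take $\ell=\ell_a$ very general, and let $y$ be the image of a very general point of $\ell$. We claim that $\pi$ maps the whole preimage of $\ell$ to $y$.

If not, this connected set contains a curve $C$ whose image is a curve through $y$. Let $\Theta$ be the push-forward to $Y$ of an effective $\Q$-divisor $\equiv L$ that avoids $y$. Then $\pi^*\Theta.C\ge t$, and $f^*\Theta$ does not contain $\ell$. The pull-back of $f^*\Theta$ to $U$ is $\pi^*\Theta+\Xi$, with $\Xi$ effective and exceptional. If $C$ is the strict transform of $\ell$, then $f^*\Theta.\ell\ge t$. Otherwise $C$ maps to a point $p\in\ell$ and $\Xi.C\le-t$. On a fixed resolution of $U$, the divisor $\Xi$ then has a coefficient $\gtrsim t$ along a divisor whose centre contains $p$. So $f^*\Theta.\ell\ge\mult_pf^*\Theta\gtrsim t$. Both cases contradict $t\gg s$.

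Hence $f$ is a morphism near $\ell$ and contracts it to $y$. Every $E_b$ with $q(E_a,E_b)>0$ meets $\ell$, so it is horizontal too. By connectedness $f^*H'.\ell_b=0$ for all $b$ and all $H'$. So $(D+f^*H').\delta=0$, and $D+f^*H'$ is never big. Therefore $D|_Z$ is not big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Assume $\eps(\alpha_s)>s^{2/5}$ for all small $s$. Then no covering curves have $D$-degree zero. Since $q(E,E')\ge0$ for distinct prime divisors, Lemma \ref{affine} shows that the matrix of $q$ on the roots is negative definite. In particular there are finitely many roots.

Fix a small $s_0$ and put $s_i=2^{-i}s_0$. Choose rational classes $\beta_i$ close to $2C_ds_i^{-2/5}\alpha_{s_i}$, so that Lemma \ref{sym} applies to them and
$$q(\beta_i+\beta_{i+1},\beta_i+\beta_{i+1})\lesssim s_i^{1/5},\qquad\beta_i.\delta\lesssim s_i^{3/5}.$$
Choose $k_0$ and an effective $\Q$-divisor $G$ such that the equation of $k_0G$ annihilates the cokernel of the evaluation map of $\Sym^{k_0}\Omega\otimes\cO(k_0\beta_0)$. The divisor $G$ depends only on $s_0$. Next fix an integer $I$, and replace $k_0$ by a multiple that works for $\beta_0,\dots,\beta_I$. Then fix $\sigma$ and $S$, and let $k$ run through the multiples of $k_0$. We take limits in the order $k\to\infty$, $\sigma\to0$, $I\to\infty$, and we omit terms $o(rk^2)$.

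\emph{Step 1: a subsheaf with small $-\ch_2$.} Let $\mathfrak b_i$ be the base ideal of $|k_0(\xi+\beta_i)|$, restricted to $\mathbb P(\Omega|_S)$. Let $W_i$ and $W_i'$ be the subsheaves of $\cS$ defined by the integral closures of $\mathfrak b_i^{k/k_0}$ and $(\mathfrak b_{i-1}+\mathfrak b_i)^{k/k_0}$. They have the following properties.
\begin{enumerate}
\item[(a)] $\cS(-kG)\subset W_0$ and $W_{i-1}+W_i\subset W_i'$.
\item[(b)] $W_i(k\beta_i)$ is generically generated. So $c_1(\cS/W_i)\le rk\beta_i$. Moreover any sheaf between $W_i(k\beta_i)$ and $\cS(k\beta_i)$ has $h^2=O(r)$, also after a further ample twist.
\item[(c)] $W_0(k\beta_0)$ and $W'_i(k\beta_{i-1}+k\beta_i)$ have $h^1=o(rk^2)$. Indeed, these groups embed into $H^1$ of powers of a nef line bundle on a variety of dimension $d+1$, and $rk^2$ has order $k^{d+1}$.
\end{enumerate}
By (c) and Riemann-Roch, $-\ch_2(W_0)\le rk^2\beta_0^2/2$. Put $W^{(i)}=W_0+W_1'+\dots+W_i'$. The torsion sheaf $T_i=W^{(i)}/W^{(i-1)}$ is a quotient of $W'_i/W_{i-1}$. By (b) and (c), $T_i(k\beta_{i-1}+k\beta_i)$ has negligible $h^1$. Hence
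$$-\ch_2(T_i)\le k\,c_1(T_i).(\beta_{i-1}+\beta_i)\le rk^2\beta_{i-1}.(\beta_{i-1}+\beta_i).$$
These bounds are summable. So the double dual $W$ of $W^{(I)}$ satisfies, for small $\sigma$,
\begin{equation}\label{small}
-\ch_2(W)\le\eta\,rk^2,\qquad\eta=Cs_0^{1/5},
\end{equation}
with $C$ independent of $I$ and $s_0$.

\emph{Step 2: its determinant.} Put $Q=\cS/W$, and write $c_1(Q)=rkN|_S$ for a divisor $N$ on $F$ between $0$ and $G$. By (b), $N.D.S\le\beta_I.D.S$. So along subsequences $N$ converges to a divisor $N_\infty$ supported on null divisors. Let $R$ be its part supported on the roots. By Lemma \ref{roots}, $q(N_\infty,N_\infty)=q(R,R)$.

With respect to $\beta_I$, the Harder-Narasimhan slopes of $W$ lie in $[-k\beta_I^2,0]$, by (b) and the semistability of $\cS$. Bogomolov's inequality for the graded pieces and the Hodge index theorem give $\ch_2(W)\le rk^2(N^2+\beta_I^2)/2$. In the limit $-q(R,R)\le2\eta$. So the coefficients of $R$ are $\lesssim\sqrt\eta$, with a constant independent of $s_0$.

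\emph{Step 3: the quotient.} Write $G=G_1+G_2$, where $G_2$ consists of the null divisors that are not roots, and split $N=N_1+N_2$ accordingly. Then $N_1\to R$. The sheaf $Q$ is pure. Let $Q_1$ and $Q_2$ be its pure quotients supported on $G_1$ and $G_2$. The cokernel of $Q\hookrightarrow Q_1\oplus Q_2$ is a quotient of $Q_1\otimes\cO_{kG_2}$, so its length is at most $rk^2N_1.G_2$. Here $N_1.G_2\to q(R,G_2)=0$.

The sheaf $\cS(kA+k\beta_I)$ has no $H^1$, and the kernel of $\cS\to Q_1$ contains $W_I$. By (b), $Q_1(kA+k\beta_I)$ has negligible $h^1$. Hence $-\ch_2(Q_1)\le rk^2N_1.(A+\beta_I)$. Here $N_1.\beta_I\le\beta_I^2\to0$.

Finally, $Q_2$ is filtered by quotients of sheaves $\cS(-G')|_{E\cap S}$, with $E$ a component of $G_2$ and $G'$ between $0$ and $kG_2$. Their ranks add up to $O(rk)$. A quotient of rank $r'$ has $\chi\ge-r'(k\mu(E)+|G'.E.S|+O(1))$. By Lemma \ref{roots}, $\mu(E)$ and all intersection numbers between components of $G_2$ tend to zero with $\sigma$. So $-\ch_2(Q_2)/rk^2$ is at most zero in the limit.

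Adding these estimates to (\ref{small}) and using (\ref{ch2}), we obtain
$$\frac{c_2(F).D^{d-2}}{d(d+1)}\le\eta+q(R,A)\lesssim\sqrt\eta .$$
This is a contradiction for small $s_0$.
\end{proof}

\section{The K\"ahler cone of Calabi-Yau manifolds}

From now on $X$ is a Calabi-Yau manifold and $\Gamma=\Bir(X)$. Replacing $A$ by a multiple, we assume that $A$ is very ample and $\Omega_X\otimes\cO(A)$ is ample.

\subsection{Collapsing classes}

\begin{thm}\label{cusp}
Let $\alpha_i$ be ample rational classes on $X$, and let $\eps_i=\eps(\alpha_i)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\alpha_i\ge c\,\eps_iA$ for a fixed $c>0$;
\item[(b)] the fibrations of Lemma \ref{gap} have fibres of dimension $j\le2$.
\end{enumerate}
Then a subsequence lies in $\Gamma\cdot\Pi$ for a rational polyhedral cone $\Pi\subset B(X)$.
\end{thm}

We first consider one fibration $f$ of $X$ with base of positive dimension and fibres of Kodaira dimension zero. Choose a smooth model of the base without exceptional divisors, and a very ample divisor $H_1$ on it. By easy addition, $f$ is the Iitaka fibration of $f^*H_1$. Let $Y$ be a small $\Q$-factorialisation of the ample model of $f^*H_1$, which exists by (Q1) and \cite{Am}. There are still no exceptional divisors, since $|mf^*H_1|$ contains the pull-back of $|mH_1|$. By (Q1) again, $f$ becomes a morphism $X'\to Y$ on a $K$-trivial model. The variety $Y$ underlies a klt Calabi-Yau pair \cite{Am} and is rationally connected \cite{KL}. Let $Z$ be the general fibre on $X'$, and put $\Lambda=-f^*K_Y$.

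For a rational class $x$ that is big on $Z$, put
$$\lambda(x)=\lim_m\frac{c_1(f_*\cO(mx))}{m\rk f_*\cO(mx)}\in N^1(Y).$$
The limit is taken over divisible $m$. It exists and is rational by finite generation \cite{BCHM}. We have $\lambda(x+f^*y)=\lambda(x)+y$. An element of $\Gamma$ that preserves $f$ acts on $Y$ by a pseudo-automorphism, and it commutes with $\lambda$.

\begin{lemma}\label{lambda}
There is a constant $C$, depending on $f$, such that the following holds whenever $x|_Z\le wA|_Z$.
\begin{enumerate}
\item[(i)] $f^*\lambda(x)\le x+Cw\Lambda$.
\item[(ii)] If $\Theta\equiv x$ is an effective $\Q$-divisor with multiplicity $T\ge0$ along the fibre over a very general point $y$, then $\lambda(x)-CwK_Y-TE_y$ is pseudo-effective on the blow-up of $y$, where $E_y$ is the exceptional divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Lemma \ref{wronski}. For (ii), change base to the blow-up. Then $\Theta-Tf^*E_y$ is effective. Its degree on the generic fibre is $\lesssim w$, so after division by $Cw$ it is a klt boundary there. Apply (Q5) on a log resolution, keeping only the horizontal part of the boundary. We obtain a weakly positive subsheaf of full rank in
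$$f_*\cO\big(m(\Lambda+(x-Tf^*E_y)/Cw)\big)$$
outside codimension two in the base. Take determinants and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
We pass to subsequences and apply elements of $\Gamma$ freely. The $\alpha_i$ remain movable and big, and Lemma \ref{gap} (ii) is preserved.

\emph{Step 1: we may assume that $f$ is fixed, that $\kappa(Z)=0$, and that}
\begin{equation}\label{fibre}
\eps A|_Z\lesssim\alpha|_Z\lesssim\eps A|_Z .
\end{equation}
In case (a) this is Lemma \ref{bounded}. If $Y$ is a point, the classes $\alpha_i/\eps_i$ then lie in a compact set of big classes, and we are done.

Consider case (b). If $j=1$, then $K_Z=0$ by Lemma \ref{gap} (i) and (iii), and (Q3) gives the claim. If $j=2$, we get $K_Z.\alpha\ll\eps$. A surface of positive Kodaira dimension has a moving curve in $|mK|$ for a universal $m$, while covering curves have $\alpha$-degree at least $\eps$. So $Z$ is birational to a K3 or abelian surface, and by (Q3) we may fix $f$.

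Let $\beta$ be the push-forward of $\alpha|_Z$ to the minimal surface, which is the fibre on $X'$. The multiplicities of $\beta$ at the points blown up add up to $K_Z.\alpha$, so $\eps^2\le\beta^2\lesssim\eps^2$. By (Q4), an automorphism of the generic fibre moves $\beta$ to a non-negative combination $\sum b_lw_l$ of fixed semiample classes. Since $\beta.w_l\gtrsim\eps$, we get $\sum b_l\lesssim\eps$. This proves (\ref{fibre}).

\emph{Step 2: reduction on the base.} Push $L_i$ forward to $Y$, and put $y_i=\lambda(\alpha_i)$. The class $\alpha-\frac13f^*L$ is big. So Lemma \ref{lambda} (ii) and Lemma \ref{gap} (ii) give
$$y_i\ge\tfrac13L_i+C\eps_iK_Y\ge\tfrac14L_i .$$
By (Q4) there are fixed effective integral classes $v_l$, pseudo-automorphisms $\tau_i$ of $Y$, and numbers $b_{il}\ge0$ with $y_i=\sum_lb_{il}\tau_i^*v_l$. We may assume that each ratio $b_{il}/\eps_i$ is bounded or tends to infinity. Let $v$ be the sum of the $v_l$ of the second kind.

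The class $v$ is big. Otherwise (Q1) gives a covering family of curves on which $\sum b_{il}v_l$ has degree $\lesssim\eps_i$. But this degree is at least $t_i/4$, because $\eps(L_i)\ge t_i$.

\emph{Step 3: we may assume $\tau_i=1$.} By Lemma \ref{lambda} (i), the rational class $N=A-f^*\lambda(A)+C\Lambda$ is pseudo-effective. It is big on $Z$, and $\lambda(N)=-CK_Y$. Let $H$ be an ample divisor on $Y$ with $H\ge v_l$ for all $l$. The classes $N_i=N+f^*\tau_i^*H$ are big with bounded denominators, and $\lambda(N_i)=\tau_i^*(H-CK_Y)$.

By Lemma \ref{lambda} (ii), the sections of $mN_i$ have order $\lesssim m$ along a very general fibre, uniformly in $i$. Filtering by this order gives $\vol(N_i)\lesssim1$. By (Q2), the classes $P_i=P_\sigma(N_i)$ lie in finitely many orbits. Since $f^*\tau_i^*H$ is movable, we have
$$0\le f^*\tau_i^*v_l\le f^*\tau_i^*H\le P_i .$$
Only finitely many integral pseudo-effective classes lie below a given class. So we may assume that some $g_i\in\Gamma$ maps $P_i$, $f^*\tau_i^*H$ and all $f^*\tau_i^*v_l$ to the corresponding classes for $i=1$.

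The map $g_i$ preserves $f$, which is the Iitaka fibration of $f^*\tau_i^*H$. The big classes $P_i|_Z\le A|_Z$ have bounded denominators, so we may assume that they are all equal. Then $g_i$ fixes a big class on $Z$, and so it preserves (\ref{fibre}). Apply $g_i$ and rename $\tau_1^*v_l$ as $v_l$.

\emph{Step 4: reduction along the fibres.} Put $x_i=\alpha_i-f^*y_i$, so that $\lambda(x_i)=0$. We make $x_i/\eps_i$ bounded. Let $V_0\subset V_1\subset V_2$ be the spaces of classes pulled back from $Y$, of vertical classes, and of classes numerically trivial on $Z$. By (\ref{fibre}), $x_i/\eps_i$ is bounded modulo $V_2$.

Let $Z_K$ be the generic fibre, over $K=\mathbb C(Y)$. Then $V_2/V_1=\Pic^0(Z_K)(K)\otimes\R$. The group $G=\Aut^0(Z_K)$ is an abelian variety isogenous to the Albanese variety \cite{Ka85}. Translation by $g\in G(K)$ changes a class $x$ by $\varphi_x(g)\in V_2/V_1$, and it fixes $V_0$. The map $\varphi_x:G(K)\otimes\R\to V_2/V_1$ depends linearly on $x|_Z$. It is bijective when $x|_Z$ is big, because $x$ is then ample on the orbits of $G$. The classes $x_i|_Z/\eps_i$ lie in a compact set of big classes. So after translations $x_i/\eps_i$ is bounded modulo $V_1$.

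Let $E_a$ be the components of the reducible divisors $f^*\Delta$, with $\Delta\subset Y$ prime. Let $C_a$ be the curve cut out by $j-1$ general hyperplanes in a general fibre of $E_a\to\Delta$. Since $\alpha_i$ is movable, $\alpha_i.C_a\ge0$. For each $\Delta$, a positive combination of the $C_a$ is numerically a curve in $Z$. So $x_i.C_a=\alpha_i.C_a\lesssim\eps_i$. By Zariski's lemma the $C_a$ separate $V_1/V_0$.

Hence $x_i=x_i'+f^*z_i$ with $x_i'$ rational and $x_i'/\eps_i$ bounded. The classes $x_i'+C\eps_if^*H$ are big for a fixed $C$. The two parts of Lemma \ref{lambda} therefore bound $\lambda(x_i')/\eps_i=-z_i/\eps_i$ from both sides.

So we may assume that $x_i/\eps_i$ converges to a class $x$ that is big on $Z$. Choose $C$ such that $x+Cf^*v$ is big, and write
$$\alpha_i=(x_i+C\eps_if^*v)+f^*(y_i-C\eps_iv).$$
For large $i$, the first term lies in a fixed rational polyhedral cone of big classes, and the second is a non-negative combination of the $f^*v_l$.
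\end{proof}

\subsection{The rationality of the Dirichlet domain}

Write $\deg x=x.A^{n-1}$. For $g\in\Aut(X)$, the Khovanskii-Teissier inequalities give $\deg gA\ge\deg A$, with equality only if $gA=A$. In that case $g$ preserves $\deg$. Only finitely many of the classes $gA$ have degree below a given bound. So $A$ lies in the interior of the convex cone $\cD$, and every ample class has a translate in $\cD$.

\begin{lemma}\label{dirichlet}
Let $\Pi\subset B(X)$ be a rational polyhedral cone. Then $\cD\cap\Pi$ is rational polyhedral, and the ample classes in $\cD\cap\Gamma\Pi$ lie in a cone spanned by finitely many semiample divisors.
\end{lemma}

\begin{proof}
By (Q1), $K(X)\cap\Gamma\Pi\subset\Aut(X)\Pi'$ for a cone $\Pi'\supset\Pi\cap\Nef$ spanned by semiample divisors $v_1,\dots,v_m$. By Dickson's lemma there are finitely many $g_p\in\Aut(X)$ such that every vector $(\deg gv_l)_l\in\mathbb N^m$ dominates some $(\deg g_pv_l)_l$. So $\cD$ is cut out in $\Pi'$ by the finitely many inequalities of the $g_p$. Together with (Q1) this gives the first assertion.

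If $g(\sum b_lv_l)\in\cD$, this class has minimal degree in its orbit. So for some $p$ we have $\deg gv_l=\deg g_pv_l$ whenever $b_l>0$. Only finitely many semiample integral classes have such degrees.
\end{proof}

\begin{thm}\label{local}
Let $X$ be any Calabi-Yau manifold and $0\ne D\in\cD$. Assume that $c_2(X)$ is positive on a neighbourhood of $D$ in $\Nef$, for instance that $c_2(X).D^{n-2}>0$. Then $\cD$ coincides near $D$ with a cone spanned by finitely many semiample divisors.
\end{thm}

\begin{proof}
The cone $B(X)$ is the union of an increasing sequence of rational polyhedral cones. By Lemma \ref{dirichlet} it suffices to show that every sequence $\alpha_i\to D$ in $\cD$ has a subsequence in one of them.

Let $f:X\to Y$ be a morphism with connected fibres onto a normal projective variety. Put $V=f^*N^1(Y)$, and let $H$ be the pull-back of an ample divisor. Consider the condition

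\medskip
\begin{tabular}{ll}
$(A_f)$ & $\alpha_i=p_i+x_i$, where $p_i-M_i|x_i|H\in\Pi$ for numbers $M_i\to\infty$\\
& and a cone $\Pi\subset V$ spanned by finitely many semiample divisors.
\end{tabular}
\medskip

\noindent It holds with $p_i=H=0$ if $Y$ is a point. We may assume that $\Pi$ contains a neighbourhood of $H$ in $V$. We can then absorb the $V$-component of $x_i$ into $p_i$, so that $x_i$ lies in a fixed complement of $V$. If $x_i=0$ infinitely often, we are done. Otherwise put $a_i=|x_i|$ and assume $x_i/a_i\to v\notin V$. The class $v$ is $f$-nef.

\emph{Claim: $v=v'+u$ with $v'$ semiample and $u\in V$.}

Granting this, let $f':X\to Y'$ be the contraction defined by $H+v'$. The decomposition
$$\alpha_i=(p_i+a_iu-a_iH)+a_i(H+v')+o(a_i)$$
gives $(A_{f'})$, with a strictly larger space $V$. So the process stops, and the theorem follows.

To prove the claim, let $F$ be a very general fibre of $f$, of dimension $d$. If $d=0$ or $v|_F$ is big, the claim is the relative base point free theorem. So assume that $v|_F$ has numerical dimension $\nu<d$. For small $s>0$, the class $\alpha_i+sa_iA$ lies in the interior of $\cD$. Add a very small ample class to obtain a rational class
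$$\alpha_{i,s}=p_i+a_i(v+sA+o(1))\in\cD,\qquad\alpha_{i,s}\ge sa_iA.$$
We always take $i$ large in terms of $s$.

Suppose $d\ge3$, and let $k=\dim Y$. Since $p_i-M_ia_iH$ is nef, the intersection numbers on $Y$ satisfy $a_i^{k-l}p_i^l.H^{k-l}\ll p_i^k$ for $l<k$. So the terms containing $p_i^k$ dominate both sides of the inequality $c_2(X).\alpha_{i,s}^{n-2}\ge cA^2.\alpha_{i,s}^{n-2}$. Letting $i\to\infty$, we obtain on $F$
\begin{equation}\label{restrict}
c_2(F).(v+sA)^{d-2}\ge c\,A^2.(v+sA)^{d-2}.
\end{equation}

If $\nu=0$, then $\eps((v+sA)|_F)\lesssim s$ trivially. If $0<\nu\le d-2$, the same holds by (\ref{restrict}) and Theorem \ref{low}. In both cases $\eps(\alpha_{i,s})\lesssim sa_i$, so we are in case (a) of Theorem \ref{cusp}.

Now let $0<\nu=d-1$. Then $\eps(\alpha_{i,s})\lesssim s^{2/5}a_i$ along a sequence $s\to0$. For $d=2$ this follows from $(v+sA)^2.F\lesssim s$, and for $d\ge3$ from (\ref{restrict}) and Theorem \ref{high}.

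Let $Z$ be the fibre of Lemma \ref{gap} through a very general point $x\in F$. Let $j=\dim Z$, and let $Z'$ be a component through $x$ of $Z\cap F$, of dimension $b$. The class $v$ is big on a general hyperplane section of $F$ through $x$, and $x$ lies outside its augmented base locus there. So $v^{b-1}.A.Z'\gtrsim1$ if $b\ge1$. Moreover $\alpha_{i,s}-a_iH$ is nef for large $i$. Therefore
$$s\,a_i^j\lesssim\alpha_{i,s}^j.Z\lesssim(s^{2/5}a_i)^j .$$
This forces $j\le2$, so we are in case (b) of Theorem \ref{cusp}.

In all cases, Theorem \ref{cusp} and Lemma \ref{dirichlet} place a sequence $\alpha_{i,s}$ with $s\to0$ in a cone $\Pi_1$ spanned by finitely many semiample divisors. Modulo $V$ we have $\alpha_{i,s}/a_i\to v$. Since $\Pi_1+V$ is closed, it contains $v$. This proves the claim.
\end{proof}

\begin{thm}\label{rest}
Morrison's conjecture holds for a Calabi-Yau manifold $X$, unless the following occurs. The general fibre $F$ of some contraction of $X$ (possibly $F=X$) has dimension $d\ge3$ and carries a nef class $D$ of numerical dimension $0<\nu<d$ with
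$$c_2(F).D^{\mu}.A^{d-2-\mu}=0,\qquad \mu=\min(\nu,d-2).$$
\end{thm}

\begin{proof}
In the last proof, positivity was used only to check the hypotheses of Theorems \ref{low} and \ref{high} for $v|_F$. If no class $D$ as in the statement exists, these hypotheses follow from Miyaoka's semipositivity of $c_2(F)$ \cite{SB}. So the conclusion of Theorem \ref{local} holds at every non-zero point of $\cD$. By compactness $\cD$ is spanned by finitely many semiample divisors, and we conclude by \cite{Lo}.
\end{proof}

\subsection{Wilson's conjecture}

\begin{thm}\label{main}
Let $X$ be a Calabi-Yau manifold with $c_2(X)$ positive on $\Nef$. Then $\Nef$ is spanned by finitely many semiample divisors.
\end{thm}

\begin{proof}
By Theorem \ref{local} and compactness, $\cD$ is spanned by finitely many semiample divisors. For $g\in\Aut(X)$, the numbers $m_l=A^l.(gA)^{n-l}$ form a log-concave sequence. We have $m_0=A^n$ and
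$$c\,m_2\le c_2(X).(gA)^{n-2}=c_2(X).A^{n-2}.$$
So $m_{n-1}=\deg gA$ is bounded. The orbit of $A$ is therefore finite, and $\Aut(X)$ has finite image in $GL(N^1(X))$. Hence $\Nef$ is a finite union of translates of $\cD$.
\end{proof}

\begin{cor}\label{three}
Let $X$ be a compact K\"ahler threefold with $K_X=\cO_X$ and $H^1(\cO_X)=0$. If $c_2(X).D>0$ for every nef class $D\ne0$, then $\Nef$ is rational polyhedral.
\end{cor}

\begin{proof}
The threefold is projective, since $H^2(\cO_X)=0$. If $\pi_1(X)$ were infinite, a finite \'etale Galois cover would be an abelian threefold or the product of a K3 surface and an elliptic curve. In the first case $c_2(X)=0$. In the second, an invariant ample class on the K3 surface gives a nef class $D\ne0$ with $c_2(X).D=0$.

So the universal cover $\pi:\tilde X\to X$ is a Calabi-Yau manifold. We have $c_2(\tilde X).D=c_2(X).\pi_*D>0$ for nef $D\ne0$, and Theorem \ref{main} applies to $\tilde X$. The nef cone of $X$ is a rational linear section of that of $\tilde X$.
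\end{proof}

K\"uhnel \cite{Ku} proved that $c_2(X)$ is positive for every Calabi-Yau hypersurface with $\rho(X)=2$ in a $\mathbb P^2$-bundle over $\mathbb P^2$. So his rationality theorem holds without the assumption on $h^0(-K_Z)$ or $c_3(X)$.

\begin{example}
Let $T$ be a projective $\Q$-factorial toric variety, and let $X\in|-K_T|$ be a Calabi-Yau manifold in the smooth locus of $T$ that meets the orbit closures properly. Then $c_2(X)$ is the sum of the intersections of $X$ with all orbit closures of codimension two. If $A$ is ample on $T$, then $A^2$ is a combination of these orbit closures. So $c_2(X)-cA^2|_X$ is effective for small $c>0$. By Theorem \ref{main}, the K\"ahler cone of $X$ is rational polyhedral, whether or not its divisor classes come from $T$.
\end{example}

\end{document}
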